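\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\bV}{\mathbb V}
\newcommand{\1}{\mathbf 1}
\newcommand{\ca}{\mathcal A}
\newcommand{\ck}{\mathcal K}
\newcommand{\cl}{\mathcal L}
\newcommand{\cn}{\mathcal N}
\newcommand{\co}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cu}{\mathcal U}
\newcommand{\cw}{\mathcal W}
\newcommand{\cx}{\mathcal X}
\newcommand{\cy}{\mathcal Y}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sv}{\mathsf v}
\newcommand{\sw}{\mathsf w}
\newcommand{\rD}{\mathrm D}
\newcommand{\rd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\vp}{\varphi}
\newcommand{\jb}[1]{\langle #1\rangle}

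\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A cubic Schr\"odinger equation with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60H15; 35Q55; 60H07}
\keywords{Stochastic Schr\"odinger equation, space-time white noise, renormalization, critical regularity.}

\begin{document}

\begin{abstract}
We solve the cubic Schr\"odinger equation on the line with a spatially localized nonlinearity and an additive space-time white noise. The regularity of this noise is critical for both the deterministic and the probabilistic scaling. After a Wick-type renormalization, the frequency-truncated solutions converge almost surely and globally in time, in the focusing and in the defocusing case. The limit does not depend on the truncation profile and is a strong solution of the renormalized equation. For the unforced equation, the same proof gives global solutions with white noise data and the invariance of white noise. No integrable structure is used.
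\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{General introduction}

Our object is the equation
\begin{equation}\label{formal}
\imath\partial_t u-\Delta u=\la\rho^2|u|^2u+\xi\, ,\qquad t\geq 0\, ,\ x\in\R\, ,
\end{equation}
where $\xi$ is a complex space-time white noise, $\la\in\R$, and $\rho$ is a real test function, normalized by $\int\rho^2=1$.

This is the framework of Deya, Schaeffer and Thomann \cite{DST}: a rough noise acts on the whole space, while the nonlinearity is confined by $\rho$. These authors treated the nonlinearity $\rho^2|u|^2$ and a fractional noise of index $(H_0,H_1)$, on a short random time interval. In dimension one their condition is $\alpha_H:=2H_0+H_1-2>-\frac3{20}$. White noise corresponds to $\alpha_H=-\frac12$. Here is an informal version of what we prove.

\begin{theorem}
For every $\la\in\R$, the renormalized equation \eqref{formal} has a global solution starting from $0$, which is an adapted function of $\xi$. It is the almost sure limit of the frequency-truncated solutions, whatever the truncation profile.
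\end{theorem}

The precise statement is Theorem \ref{main}, which also covers white noise initial data.

\smallskip

For the cubic equation, the exponent $-\frac12$ is an obstacle in three ways. The space $H^{-1/2}$ is scaling critical, and the linear solution just fails to belong to it, even locally. The same exponent is critical for the probabilistic scaling of Deng, Nahmod and Yue, whose theory of random tensors \cite{DNY} is subcritical. Lastly, the local smoothing effect \cite{CS}, on which \cite{DST} is built, gains one derivative, and the potential $|u|^2$ costs slightly more than one.

The problem of solving the cubic equation with space-time white noise was put forward on the circle by Forlano, Oh and Wang \cite{FOW}, who also explain its role in fiber optics. They proved local well-posedness for the noise $\jb{\partial_x}^{-\eps}\xi$, $\eps>0$. Schaeffer \cite{Sch} describes the white noise problem as a major objective of the field. His results on $\R^d$, and those of Deya, Fukuizumi and Thomann \cite{DFT} on the circle, concern quadratic equations with smoother noises. White noise has been reached for equations with stronger dispersion, as a forcing for KdV \cite{Oh} and as initial data for the fourth-order Schr\"odinger equation \cite{OTW}. Very recently, Deya \cite{Deya} proved that the Galerkin approximations of the \emph{unforced} defocusing cubic equation on the circle converge for white noise data. That proof constructs Birkhoff coordinates, and so rests on complete integrability. In \eqref{formal} the forcing destroys the conservation laws, and the coefficient $\rho^2$ destroys the Lax pair.

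As far as we know, Theorem \ref{main} is the first construction of strong solutions, even for short times, for a cubic Schr\"odinger equation driven by space-time white noise.

\subsection{Step 1: The linear and the truncated equations}

Our white noises are circular: $\mathbb E|\xi(\vp)|^2=\|\vp\|_{L^2}^2$ and $\mathbb E[\xi(\vp)^2]=0$. Let $\zeta$ be a white noise on $\R$, independent of $\xi$, and fix $\sigma,\nu\geq0$. Let $\Psi$ solve
$$\imath\partial_t\Psi-\Delta\Psi=\sqrt\nu\,\xi\, ,\qquad \Psi_0=\sqrt\sigma\,\zeta\, .$$
If $S_t$ is the Fourier multiplier with symbol $e^{\imath t\eta^2}$, then $\Psi_t=S_tW_t$, where $W$ is a cylindrical Brownian motion of intensity $\nu$ started from $\sqrt\sigma\zeta$. Thus $\Psi_t$ is a white noise of variance $\sigma+\nu t$, and $\chi\Psi\in\mathcal C([0,T];\cw^{-\alpha,\infty})$ for all test functions $\chi$ and all $\alpha>\frac12$.

Set $\theta:=\rho^2$ and
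\begin{equation}\label{defN}
\cn(z):=\theta\,\Big(|z|^2-2\int_\R\theta|z|^2\Big)\,z\, .
\end{equation}
A \emph{profile} is an even, real test function $m$ which equals $1$ near the origin. Let $P_n$ be the multiplier with symbol $m(2^{-n}\eta)$, and consider
\begin{equation}\label{trunc}
\imath\partial_tu_n-\Delta u_n=\la P_n\cn(P_nu_n)+\sqrt\nu\,\xi\, ,\qquad u_n(0)=\sqrt\sigma\,\zeta\, .
\end{equation}

\begin{proposition}\label{prop:trunc}
Almost surely, \eqref{trunc} has a unique solution in $\Psi+\mathcal C(\R_+;L^2(\R))$. For each $t$, $u_n(t)$ is a white noise of variance $\sigma+\nu t$.
\end{proposition}

The periodic counterpart of this fact is pointed out in \cite{FOW}.

\subsection{Step 2: Interpretation of the equation}

\begin{definition}\label{def:sol}
A \emph{Wick solution} is a continuous process $u$ with values in $\mathcal D'(\R)$, adapted to the filtration of $(\zeta,\xi)$, with the following property. For every profile, $\cn(P_nu)$ converges almost surely in $\mathcal D'((0,\infty)\times\R)$, and
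$$\imath\partial_tu-\Delta u=\la\lim_{n\to\infty}\cn(P_nu)+\sqrt\nu\,\xi\, .$$
\end{definition}

\begin{remark}
Formula \eqref{defN} is the localized form of Bourgain's renormalization $|u|^2-2\int_{\mathbb T}|u|^2$ \cite{Bou96}, which is the one used in \cite{FOW,Deya}. The counterterm is a random function of time alone, as is the coefficient introduced in \cite{DFT}. Its expectation alone does not renormalize even the first Picard iterate. With that choice only the first term of the kernel \eqref{Gamma} would remain, and the variance would contain the integral $\iint_{|y|,|y'|\leq2^n}\jb{yy'}^{-2}dy\,dy'\sim n$.
\end{remark}

\subsection{Step 3: Global solutions}

\begin{theorem}\label{main}
Let $\la\in\R$ and $\sigma,\nu\geq0$. There is a process $u$ with $u_0=\sqrt\sigma\zeta$ such that:

\smallskip
\noindent $(i)$ For every $\alpha>\frac12$ there is $c>0$ such that, for every profile, every $T>0$ and every test function $\chi$, almost surely
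$$\big\|\chi(u_n-u)\big\|_{\mathcal C([0,T];\cw^{-\alpha,\infty})}=O(2^{-cn})\, .$$

\noindent $(ii)$ The process $u$ is a Wick solution.

\smallskip
\noindent $(iii)$ For every $t\geq0$, $u_t$ is a white noise of variance $\sigma+\nu t$.

\smallskip
\noindent If $\sigma>0$, then $(i)$ and $(ii)$ also hold for the initial data $\phi+\sqrt\sigma\zeta$, for any $\phi\in L^2(\R)$.
\end{theorem}

The choice $(\sigma,\nu)=(0,1)$ gives \eqref{formal}. The choice $(\sigma,\nu)=(1,0)$ gives the invariance of white noise for the unforced equation.

\begin{remark}
The theorem has three limitations. The cut-off $\rho$ is essential to the proof, and we say nothing about the periodic problem of \cite{FOW}. Uniqueness is meant in the sense of $(i)$: we do not prove it in the whole class of Definition \ref{def:sol}. Nonzero deterministic data are not covered when $\sigma=0$.
\end{remark}

We do not set up a fixed-point problem. Instead we differentiate the solution with respect to the truncation, which requires a bound on the linearized flow. At frequency $N$, the linearized nonlinearity has norm at most $N^\eps$ in the natural spaces, but we cannot make this norm small. Three observations make up for the lack of smallness.

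\smallskip
\noindent $\bullet$ On a fixed Wiener chaos, the generator of the nonlinear flow, integrated over a time interval $I$, has norm $O((|I|\log N)^{1/2})$. Its worst part cancels because the equation is Hamiltonian and the spectrum of the noise is flat. Hence, for times $N^{-\gamma}$, the solution is a polynomial in the coupling constant, up to an arbitrary negative power of $N$.

\smallskip
\noindent $\bullet$ For couplings of size $N^{-\eps}$ the linearized equation is perturbative. A polynomial of fixed degree can be extrapolated from these couplings to $\la$, at a cost $N^{O(\eps)}$.

\smallskip
\noindent $\bullet$ Fast waves leave the support of $\rho$ and do not return. Long times are therefore governed by a weak norm of the linearized solution, and this norm changes by only $N^{-c}$ when $N$ is doubled.

\smallskip
Several tools are borrowed. Fock space analysis of a generator appears in \cite{GP} for the Burgers equation, and in \cite{Deya} for the periodic Schr\"odinger equation. Oscillatory time integrals are treated as rough signals in \cite{Gub}. Our reduction of all iterates to the first two follows Lyons' extension theorem \cite{Lyo}. The passage from small to large times in Section \ref{sec:end} is a variant of Bourgain's invariant measure argument \cite{Bou94}.

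\subsection{Notations}\label{sec:not}

We fix $T,\la,\sigma,\nu,\rho$, a compact interval $\ck$ containing the support of $\rho$, and two profiles $m^0,m^1$. The letters $I,J$ denote subintervals of $[0,T]$, and $N=2^n\geq2$. A \emph{truncation at scale $N$} is a multiplier $P$ with symbol $m=\tilde m(\cdot/N)$, where $\tilde m$ is a convex combination of $m^0$, $m^0(\cdot/2)$ and $m^1$. A \emph{segment at scale $N$} is an affine family of such truncations, indexed by $a\in[0,1]$. \emph{A dot always stands for $\partial_a$.} Note that $\dot m$ is supported in $|\eta|\sim N$. We write $Z:=P\Psi$, and $C_t$ is the convolution kernel of $P^2S_t$.

In the space-time frequency variables $(\tau,\eta)$, set
$$\sw:=\jb\eta+|\tau-\eta^2|\, ,\qquad\sw_N:=\jb\eta+\min(|\tau-\eta^2|,N^4)\, ,$$
$$\|f\|_\cx^2:=\iint\sw_N|\hat f|^2\, ,\qquad\|f\|_{\cx'}^2:=\iint\sw_N^{-1}|\hat f|^2\, ,\qquad\|f\|_\cy^2:=\iint\sw^{-5/2}|\hat f|^2\, .$$
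Then $\cx\subset L^2\subset\cx'\subset\cy$, the space $\cy$ does not depend on $N$, and $\iint\sw^{-5/2}<\infty$. A shift of the frequency by $\varpi\in\R^2$ changes $\sw$ and $\sw_N$ by a factor $O(\jb\varpi^2)$, so test functions are multipliers on these spaces. Operators are real-linear.

A bound containing $N^\eps$ or $N^{-A}$ is asserted for all $\eps>0$ or all $A>0$. For nonnegative random variables, $X\prec Y$ means that $\bP(X>N^\eps Y)\lesssim_{\eps,A}N^{-A}$. All constants are uniform in the intervals, the truncations, and coupling constants in a bounded set. For deterministic $Y$, the bounds $\|X\|_{L^p(\Omega)}\lesssim N^\eps Y$, $p<\infty$, imply $X\prec Y$.

The relation $\prec$ is stable under maxima of polynomially many variables. It therefore passes to suprema over a box of polynomial size, provided the H\"older constant in the parameter is $\prec$ some power of $N$. We use this without comment: the relevant H\"older constants are polynomial in $N$, in local H\"older norms of $P\Psi$, and in the quantity \eqref{crude}.

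\subsection{Outline of the study}
Section \ref{sec:sto} contains the probabilistic estimates, and Section \ref{sec:det} the deterministic ones. They are combined in Section \ref{sec:solve}. The convergence of the Picard iterates is proved in the appendix (Section \ref{sec:app}).

\section{Stochastic constructions}\label{sec:sto}

\subsection{Proof of Proposition \ref{prop:trunc}}

Set $B_t(y):=-\imath S_{-t}P\cn(PS_ty)$. Given $J=[s_*,t_*]$ and $g\in\R$, consider the equation in $L^2(\R)$
\begin{equation}\label{eqv}
v_t=g\int_{s_*}^tB_r(W_r+v_r)\,dr\, ,\qquad t\in J\, ,
\end{equation}
and put $z_t:=PS_t(W_t+v_t)$. For $J=[0,T]$, $g=\la$ and $P=P_n$, this is \eqref{trunc} with $u_n(t)=S_t(W_t+v_t)$. The vector field is Lipschitz on bounded sets, so solutions are unique. Proposition \ref{prop:trunc} is thus contained in the following lemma.

\begin{lemma}\label{lem:inv}
Almost surely, \eqref{eqv} has a solution on $J$. For each $s\in J$, the process $(W_r+v_s)_{r\geq s}$ has the law of $(W_r)_{r\geq s}$.
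\end{lemma}

\begin{proof}
Let $\pi_j$ project on the first $j$ Hermite functions, and let $v^j$ solve \eqref{eqv} with the field $\pi_jB_t(\pi_j\cdot)$. This is the Hamiltonian field on $\mathbb C^j$ of the real, phase-invariant function $y\mapsto H(PS_ty)$, where $H(z)=\frac12\int\theta|z|^4-(\int\theta|z|^2)^2$. Its flow preserves the Lebesgue measure and the norm, hence every centered isotropic Gaussian law. Alternate this flow with the increments of $\pi_jW$ on a time grid, and let the mesh tend to zero. This proves the lemma for $v^j$.

In particular $\mathbb E\sup_t\|v^j_t\|_{L^2}\leq|g|\int_J\mathbb E\|B_r(\pi_jW_r)\|_{L^2}dr$ is bounded in $j$. By compactness, $PS_t(1-\pi_j)\to0$ in norm from $L^2$ to $\mathcal C(\ck)$, uniformly in $t$. Moreover $PS_t(1-\pi_j)W_t\to0$ in $L^p(\Omega\times J;\mathcal C(\ck))$ for all $p<\infty$. By Gronwall's lemma, $(v^j)$ is Cauchy in probability in $\mathcal C(J;L^2)$. Its limit has the required properties.
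\end{proof}

As a first consequence,
\begin{equation}\label{crude}
\sup_{t\in J}\|v_t\|_{L^2}\leq|g|\int_J\|B_r(W_r+v_r)\|_{L^2}\,dr\prec N^C\, .
\end{equation}

\subsection{The generator on polynomials}

A \emph{polynomial} is a continuous polynomial function $\co=\co(W)$, with values in a Hilbert space, of the restrictions to $[0,T]\times\ck$ of finitely many fields $\psi(-\imath\partial_x)S_tW_t$, $\psi\in\mathcal C^\infty_c$. It is \emph{posterior to $s$} if it only depends on $(W_t)_{t\geq s}$. Implicit constants may depend on the degree, but the exponents $C$ in Sections \ref{sec:sto} and \ref{sec:solve} do not.

Let $\rD\co$ be the derivative of $\co$ along the paths $t\mapsto\vp+\int_0^th$, with $(\vp,h)\in L^2(\R)\times L^2([0,T]\times\R)$. Write $\partial\co[\vp]$ for the derivative along the constant path $\vp$. The \emph{generator} acts on polynomials posterior to $r$ by
$$\ca_r\co:=\partial\co\,[B_r(W_r)]\, .$$
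None of this depends on $(\sigma,\nu)$. We define $\|\co\|_\star$ as the supremum of $\|\co(W)\|_{L^2(\Omega)}$ over the laws of $W$ with $(\sigma,\nu)\in[1,2]^2$.

\begin{lemma}\label{lem:poly}
For our fixed $\sigma,\nu\geq0$, all $j\geq0$ and all $p<\infty$, we have $\|\rD^j\co(W)\|_{L^p(\Omega)}\lesssim\|\co\|_\star$. If $\co$ is posterior to $s\in J$, the same holds for $\rD^j\co(W+v_s)$.
\end{lemma}

\begin{proof}
For parameters in $[1,2]^2$, $\rD$ is the Malliavin derivative, up to an equivalent norm on the Cameron--Martin space. The mean square of the Hilbert--Schmidt norm of $\rD^j\co$ is then $\lesssim\|\co\|_\star^2$. By Wick's formula, every finite partial sum of the series defining this mean square is a polynomial in $(\sigma,\nu)$ of bounded degree. So the bound extends to any fixed $\sigma,\nu\geq0$. Hypercontractivity \cite{Jan} gives the $L^p$ bound, and Lemma \ref{lem:inv} the last claim.
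\end{proof}

\begin{lemma}\label{lem:fock}
For $\co$ posterior to $\sup I$, and for deterministic $\vp\in L^2(I\times\ck)$,
\begin{align}
\Big\|\int_I\ca_r\co\,dr\Big\|_\star&\lesssim(|I|\log N)^{1/2}\|\co\|_\star\, ,\label{fock}\\
\Big\|\int_I\int_\ck\cn(Z_r)\,\vp_r\,dx\,dr\Big\|_\star&\lesssim(\log N)^{1/2}\|\vp\|_{L^2}\, .\label{cubic}
\end{align}
Moreover $\|\ca_r\co\|_\star\lesssim N^C\|\co\|_\star$. Along a segment, the same bounds hold for $\dot\ca_r$ and $\partial_a\cn(Z_r)$.
\end{lemma}

\begin{proof}
Fix $(\sigma,\nu)\in[1,2]^2$, set $\varsigma_r:=\sigma+\nu r$, and realize $W_r$ as $\int_0^{\varsigma_r}\omega(s,\cdot)ds$ for a white noise $\omega$ on $[0,\varsigma_T]\times\R$. Each variable of a chaos kernel then consists of a \emph{date} $s$ and a frequency. The dates range over a bounded set, so it is enough to estimate kernels for frozen dates. Freezing them restricts $r$ to $\{\varsigma_r\geq\max s_i\}$, which is again an interval. We use this reduction in all computations of $\|\cdot\|_\star$.

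Let $\sv(x,y):=\theta(x)\delta(x-y)-2\theta(x)\theta(y)$, so that $\cn(z)(x)=z(x)\int\sv(x,y)|z(y)|^2dy$. The two contractions containing $C_0(0)$ cancel, and
\begin{equation}\label{wick}
\cn(Z_r)={:}\cn(Z_r){:}-2\varsigma_r\,\theta P^2(\theta Z_r)\, .
\end{equation}
We call the last term the \emph{linear part}. Its pairing with $\vp_r$ has norm $O(\|\vp_r\|_{L^2})$, and it contributes to $\ca_r$ a one-body operator of norm $O(1)$. We now discard it.

\smallskip
\noindent\textbf{Step 1: the cubic term.} Before symmetrization, the kernel in \eqref{cubic} has squared norm
\begin{equation}\label{unsym}
\int\vp_r(x)\overline{\vp_{r'}(x')}\,C_{r-r'}(x-x')\,\sv(x,y)\sv(x',y')\,|C_{r-r'}(y-y')|^2\, .
\end{equation}
The Fourier transform of $|C_t|^2$ at $k$ is a multiple of $\int m^2(\eta+k)m^2(\eta)e^{\imath t(2\eta k+k^2)}d\eta$. It is $O(N\jb{Ntk}^{-2})$ and supported in $|k|\lesssim N$, so its $L^1$ norm is $O(\min(N^2,|t|^{-1}))$. The functions $\int\sv(x,y)e^{\imath ky}dy$ are uniformly bounded, and convolution with $C_t$ is bounded on $L^2$. Hence \eqref{unsym} is at most a constant times
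$$\iint\min(N^2,|r-r'|^{-1})\,\|\vp_r\|_{L^2}\|\vp_{r'}\|_{L^2}\,dr\,dr'\lesssim\log N\,\|\vp\|_{L^2}^2\, .$$

\noindent\textbf{Step 2: the generator.} Let $\sbb^*(x)$ and $\sa^*(x)$ be the Wick multiplications by $Z_r(x)$ and $\overline{Z_r(x)}$. The ordinary multiplications are $Z_r=\sa+\sbb^*$ and $\overline{Z_r}=\sa^*+\sbb$. On polynomials posterior to $r$, adding $\vp$ to $W$ has the same effect as adding $\varsigma_r^{-1}\1_{[0,\varsigma_r]}\otimes\vp$ to $\omega$. Therefore $\ca_r=-\imath\varsigma_r^{-1}\int\big(\cn(Z_r)\sbb-\overline{\cn(Z_r)}\sa\big)dx$, and this formula extends $\ca_r$ to every finite chaos. Its Wick part is the normally ordered operator
\begin{equation}\label{normal}
-\frac{\imath}{\varsigma_r}\iint\sv(x,y)\,{:}\big(\sa^*\sa+\sbb^*\sbb+\sa\sbb+\sa^*\sbb^*\big)(y)\,\big(\sbb^*\sbb-\sa^*\sa\big)(x){:}\,dx\,dy\, .
\end{equation}
\emph{Since $\sv$ is symmetric, the terms $(\sa^*\sa)(y)(\sbb^*\sbb)(x)$ and $-(\sbb^*\sbb)(y)(\sa^*\sa)(x)$ cancel.}

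On a finite chaos, a normally ordered monomial is bounded by a constant times the norm of its kernel, viewed as an operator from the annihilated to the created variables. The monotone factor $\varsigma_r^{-1}$ is a superposition of indicators of intervals and can be ignored. Two kinds of monomials remain.

Those containing $(\sa^*\sbb^*)(y)$ annihilate one variable and create three, and those containing $(\sa\sbb)(y)$ are their adjoints. Up to complex conjugation, they are estimated by \eqref{unsym} with $\vp_r=\overline{PS_r\phi}$ and $\|\phi\|_{L^2}=1$. This gives $(|I|\log N)^{1/2}$.

The monomials $\sbb^*\sbb^*\sbb\sbb$ and $\sa^*\sa^*\sa\sa$ correspond to the form $\int_I\iint\sv\,\Phi_r\overline{\Phi'_r}$, where $\Phi_r=(PS_r\otimes PS_r)\Phi$ and $\Phi\in L^2(\R^2)$. Use Plancherel's theorem in $x+y$ and the one-dimensional $L^4_tL^\infty_x$ Strichartz estimate in $x-y$. We get $\|\Phi_r(x,x)\|_{L^4_rL^2_x}\lesssim\|\Phi\|_{L^2}$, so the form has norm $O(|I|^{1/2})$. This proves \eqref{fock}.

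For fixed $r$, all kernels have Hilbert--Schmidt norm $O(N^2)$. Finally, differentiating \eqref{wick} and \eqref{normal} in $a$ replaces one symbol $m$ by $\dot m$, which affects none of the estimates.
\end{proof}

\subsection{Expansions along the solution}

An \emph{integrand of size} $\mathfrak s\in[N^{-1},N^C]$ on $[s,t]$ is a continuous family $(f_r)$ of polynomials of bounded degree, $f_r$ being posterior to $r$, such that $\|f_r\|_\star\lesssim N^C$ and
$$\sum_j\Big\|\int_{I_j}f_r\,dr\Big\|_\star^2\lesssim\mathfrak s^2\qquad\text{for all disjoint intervals }I_j\subset[s,t]\, .$$
Its \emph{iterates} and \emph{remainders} are
$$\co_0(s,t):=\int_s^tf_r\,dr\, ,\qquad\co_k(s,t):=\int_s^t\ca_r\co_{k-1}(r,t)\,dr\, ,\qquad\cR_K(r,t):=\ca_r\co_K(r,t)\, .$$
We also write $\co_k(I)$ when $I=[s,t]$. Let $v$ solve \eqref{eqv} on $J\supset[s,t]$. Differentiating the sum $\sum_{k\leq K}g^k\co_k(r,t)(W+v_r)$ in $r$ gives the pathwise identity
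\begin{equation}\label{dyson}
\int_s^tf_r(W+v_r)\,dr=\sum_{k=0}^Kg^k\co_k(s,t)(W+v_s)+g^{K+1}\int_s^t\cR_K(r,t)(W+v_r)\,dr\, .
\end{equation}
Lemma \ref{lem:poly} applies to every polynomial on the right-hand side.

\begin{lemma}\label{lem:young}
For an integrand of size $\mathfrak s$,
\begin{equation}\label{iter}
\|\co_k(s,t)\|_\star\lesssim N^\eps\mathfrak s\,|t-s|^{k/2}\, ,\qquad\|\cR_K(r,t)\|_\star\lesssim N^C|t-r|^{K/2}\, .
\end{equation}
If $\dot f$ also has size $\mathfrak s$, the same holds for $\dot\co_k$ and $\dot\cR_K$. Furthermore,
\begin{equation}\label{transfer}
\Big\|\int_s^tf_r(W+v_r)\,dr\Big\|\prec\mathfrak s\, .
\end{equation}
\end{lemma}

\begin{proof}
For $1<p<2$ and $x_j\geq0$ we have $\sum x_j^p\leq(\sum x_j^2)^{p-1}(\sum x_j)^{2-p}$. Take $p$ close to $2$. By Lemma \ref{lem:fock}, the primitives of $\ca$ and $\dot\ca$ have $p$-variation $\lesssim N^\eps|t-s|^{1/2}$ on $[s,t]$, in operator norm. The primitive of $f$ has $p$-variation $\lesssim N^\eps\mathfrak s$. For $p<2$, Young's inequality \cite{You} states that $\|\int dX\,Y\|_{p\text{-var}}\lesssim\|X\|_{p\text{-var}}\|Y\|_{p\text{-var}}$ whenever $Y$ vanishes at an endpoint. Applying it $k$ times gives \eqref{iter} and its dotted version. For \eqref{transfer}, cut $[s,t]$ into $O(N^\eps)$ intervals of length at most $N^{-\eps}$, and use \eqref{dyson} on each of them with $K$ large.
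\end{proof}

Our main example is the $\cy$-valued integrand
\begin{equation}\label{mainf}
f_r:=\delta_r\otimes\cn(Z_r)\, ,\qquad\text{for which}\qquad\int_If_r(W+v_r)\,dr=\1_I\cn(z)\, .
\end{equation}
Apply \eqref{cubic} to plane waves and integrate against $\sw^{-5/2}$. This shows that $f$ and $\dot f$ have size $(|I|\log N)^{1/2}+N^{-1}$ on $I$. The next result is proved in Section \ref{sec:app}.

\begin{proposition}\label{prop:picard}
Consider a segment at scale $N$. For each $k\geq0$ there is $c_k>0$ such that:

\noindent $(a)$ the iterates of \eqref{mainf} satisfy $\|\dot\co_k(I)\|_\star\lesssim N^{-c_k}$;

\noindent $(b)$ for fixed $A_0$, the same bound holds for the $k$-th iterate of $\dot f$ under the generator of any truncation at a scale $N'\in[N,N^{A_0}]$.
\end{proposition}

\subsection{Bounds on the solution and on its squares}

Let $\Pi_L$, for dyadic $L\geq1$, be the Littlewood--Paley blocks in $x$. Let $Q_L$ have symbol $\psi((\tau-\eta^2)/L)$, where $\psi$ is a test function equal to $1$ on $[-1,1]$. Set
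$$V_1:=\1_J\,\theta\Big(|z|^2-\int\theta|z|^2\Big)\, ,\qquad V_2:=\1_J\,\theta z^2\, .$$
Let $\mathfrak m\geq1$ be the least number such that, for all dyadic $L\leq N^9$ and $i=1,2$,
\begin{equation}\label{model}
\|z\|_{L^\infty(J\times\ck)}\leq\mathfrak mN^{\frac12}\, ,\quad\sup_{t\in J}\|\Pi_L(\theta z_t)\|_{L^2\cap L^\infty}\leq\mathfrak mL^{\frac12}\, ,\quad\|Q_LV_i\|_{L^\infty(\R^2)}\leq\mathfrak m^2L^{\frac12}\, .
\end{equation}

\begin{lemma}\label{lem:model}
For the solution of \eqref{eqv}, $\mathfrak m\prec1$.
\end{lemma}

\begin{proof}
The functions involved decay outside a box of polynomial size, so we can work at a fixed point $(t,x)$. The first two bounds hold because $z_t$ has the law of $Z_t$.

For the third, $Q_LV_i(t,x)=\int_J\beta(r)\,(S_{t-r}V_i(r))(x)\,dr$, where $\beta(r)=L\check\psi(L(t-r))$. This is the integral along the solution of an integrand in the second chaos. Expand the outer factor $\theta$ in plane waves $e^{\imath qx}$. For fixed $q$, the kernel of the integral over $I$ is a sum of at most two terms $b(k_1,k_2)\int_I\beta(r)e^{\imath r\Phi}dr$. Here $b$ is bounded and supported in $|k_1|,|k_2|\lesssim N$, and
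$$\Phi=k_1^2\pm k_2^2-(k_1\pm k_2+q)^2\qquad\text{or}\qquad\Phi=k_1^2-k_2^2-q^2\, .$$
In each case $\Phi=l_1l_2+\text{constant}$, for affine coordinates $(l_1,l_2)$ whose linear part does not depend on $q$. They range over intervals of length $O(N)$. By Plancherel's theorem in $l_2$, the squared norm of the kernel is at most a constant times
$$\|\beta\|_{L^2(I)}^2\int\min(N,|l_1|^{-1})\,dl_1\lesssim\log N\,\|\beta\|^2_{L^2(I)}\, .$$
So the integrand has size $(L\log N)^{1/2}$, and \eqref{transfer} applies.
\end{proof}

\section{Deterministic analysis of the linearized equation}\label{sec:det}

\subsection{Convolution with the Schr\"odinger group}

Fix a real test function $\chi_0$ equal to $1$ on $[0,T]\times\ck$, and set $E\vp:=\chi_0PS_t\vp$. Choose test functions $\chi_1,\chi_2$ with $\chi_1(t)\chi_2(x)=1$ on $\operatorname{supp}\chi_0-\operatorname{supp}\chi_0$. For $\La\geq0$, let $G_\La$ be the convolution with
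$$-\imath\1_{t>0}\,e^{-\La t}\chi_1(t)\chi_2(x)C_t(x)\, .$$
If $f$ is supported in $[0,T]\times\ck$, then on this set $G_\La f$ is the damped Duhamel integral $-\imath\int_0^te^{-\La(t-s)}P^2S_{t-s}f_s\,ds$. Define $G'_\La$ in the same way, with $P\dot P$ in place of $P^2$. Set $R_\La:=G_0-G_\La$ and $R'_\La:=G'_0-G'_\La$.

\begin{lemma}\label{lem:lin}
$(i)$ Multiplication by a function $\beta$ of time has norm $\lesssim N^\eps(\|\beta\|_\infty+\operatorname{Var}\beta)$ on $\cx$ and on $\cx'$.

\noindent $(ii)$ The operators $E:L^2(\R)\to\cx$ and $G_\La:\cx'\to\cx$ are bounded uniformly in $N$ and $\La$.

\noindent $(iii)$ For $\La\geq1$, $\|R_\La\|_{\cy\to\cx}\lesssim\La$ and $\|R'_\La\|_{\cy\to\cx}\lesssim\La N^{-1/4}$.
\end{lemma}

\begin{proof}
$(i)$ It suffices to treat the indicator of a half-line, for fixed $\eta$. Up to a factor $N^{4\eps}$, the weight $\min(\jb\tau,N^4)$ is comparable to its power $1-\eps$. That power defines the sum of $H^{(1-\eps)/2}(\R)$ and a multiple of $L^2(\R)$, and the indicator is bounded on both.

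$(ii)$ The spatial Fourier transform of $\chi_1\chi_2C_t$ is $e^{\imath t\eta^2}c(t,\eta)$, where $c$ is a multiple of $\chi_1(t)\int\hat\chi_2(q)m^2(\eta-q)e^{\imath t(q^2-2\eta q)}dq$. Integration by parts in $q$ gives $|\partial_t^jc|\lesssim\jb\eta^j\jb{t\eta}^{-A}$. The symbol of $G_\La$ is
$$-\imath\int_0^\infty e^{-\imath t(\tau-\eta^2)}e^{-\La t}c(t,\eta)\,dt\, .$$
It is $O(\jb\eta^{-1})$, and $O(|\tau-\eta^2|^{-1})$ after one integration by parts. So it is $O(\sw^{-1})$. The same computation on the whole time axis bounds $EE^*:\cx'\to\cx$.

$(iii)$ The function $\beta=(1-e^{-\La t})c$ satisfies $\beta(0)=0$, $\int_0^\infty|\beta|\lesssim\La\jb\eta^{-2}$, and $|\beta'(0)|+\int_0^\infty|\beta''|\lesssim\La$. The symbol of $R_\La$ is therefore $O(\La\sw^{-2})$. The symbol of $R'_\La$ carries an extra factor $\min(1,\jb\eta/N)$, because of the support of $\dot m$.
\end{proof}

\subsection{Pointwise multiplication}

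The linearized nonlinearity is
$$\bV f:=\1_J\,\rd\cn(z)[f]=2V_1f+V_2\bar f-4\1_J\,\theta z\operatorname{Re}\int\theta\bar zf\, .$$

\begin{lemma}\label{lem:prod}
For large $N$, with $\mathfrak m$ as in \eqref{model}, we have $\|\bV\|_{\cx\to\cx'}\lesssim\mathfrak m^2N^\eps$ and
$$\big\|\1_J\,\rd^2\cn(z)[f_1,\cdot\,]\big\|_{\cx\to\cx'}\lesssim\mathfrak mN^\eps\big(\|f_1\|_\cx+N^{-1}\|f_1\|_{L^\infty(J\times\ck)}\big)\, .$$
\end{lemma}

\begin{proof}
Split each element of $\cx$ into a \emph{top piece}, with spectrum in $\{\sw\geq N^4\}$, and $O(\log N)$ pieces with spectrum in $\{\sw\sim L\}$, $L\leq N^4$. For a unit vector, their $L^2$ norms are $O(N^{-2})$ and $O(L^{-1/2})$ respectively.

Consider $\iint V_1f\bar f'$ and $\iint V_2\bar f\bar f'$. If one piece is a top piece, we use $\|V_i\|_\infty\lesssim\mathfrak m^2N$. Otherwise let $f,f'$ have weights $L,L'$. Since $V_1$ is real, we may assume $L\leq L'$. The frequencies of $V_i$ which contribute are $(\tau'\pm\tau,\eta'\pm\eta)$, and
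$$|\tau'\pm\tau-(\eta'\pm\eta)^2|\lesssim L'+|\eta\eta'|+\eta^2\lesssim LL'\, .$$
We can thus replace $V_i$ by $Q_{CLL'}V_i$, and the integral is $O(\mathfrak m^2)$. The last term of $\bV$ is bounded by means of $\cx\subset L^2_tH^{1/2}_x$ and $\sup_t\|\theta z_t\|_{H^{-1/2}}\lesssim\mathfrak m(\log N)^{1/2}$.

Up to conjugations, the second derivative paired with $f_2$ and $f_3$ is a sum of terms
$$\int_J\int\theta zf_1f_2f_3\qquad\text{and}\qquad\int_J\Big(\int\theta zf_i\Big)\Big(\int\theta f_jf_k\Big)\, ,\quad\{i,j,k\}=\{1,2,3\}\, .$$
A function without top piece satisfies $\|f\|_{L^4}\lesssim N^\eps\|f\|_\cx$, by the Hausdorff--Young inequality and $\iint_{\sw\leq N^4}\sw^{-2}\lesssim\log N$. If $f_2$ or $f_3$ is a top piece, put $z$ and $f_1$ in $L^\infty$. If only $f_1$ is a top piece, put $z$ in $L^\infty$ and $f_2,f_3$ in $L^4$. Suppose there is no top piece. In the first integral, decompose $\theta z$ into $O(\log N)$ blocks $\Pi_L(\theta z)$. For each block, one of the $f_i$ has spatial frequency $\jb\eta\gtrsim L$. We put it in $L^2$, which gains $L^{-1/2}$, and the other two in $L^4$. In the second integral we put $f_i$ in $L^2_tH^{1/2}_x$ and the other two in $L^4$.
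\end{proof}

\section{Solving the equation}\label{sec:solve}

Let $v$ solve \eqref{eqv} on $J$ with $g=\la$, and set $F:=\1_J\cn(z)$. Let $U(t,s)$ be the propagator on $L^2(\R)$ of $\partial_tw=\la\,\rd B_t(W_t+v_t)[w]$. For $h\in L^2(J\times\R)$, let $\nabla_h$ denote the derivative of the solution under the shift of $W$ by $\int_{s_*}^\cdot h$. Norms of $\nabla$ are suprema over $\|h\|_{L^2}\leq1$. The two quantities to be controlled are
$$\cl:=\sup_{s\leq t\text{ in }J}\|U(t,s)\|\, ,\qquad\Theta:=1+\|F\|_\cy+\|\nabla F\|_\cy\, .$$
Define $\bT_\La:=\sum_{k\geq0}\bV(\la G_\La\bV)^k$. This Volterra series converges on $L^2(\R^2)$, and $\bT_\La=e^{-\La t}\bT_0e^{\La t}$. Unless otherwise indicated, $\bV$ and $\bT_\La$ are measured from $\cx$ to $\cx'$. Duhamel's formula gives
\begin{gather}
\nabla_hF=\bT_0\Big(PS_t\int_{s_*}^th\Big)\, ,\qquad U(t,s)=1-\imath\la E^*\1_{[s,t]}\bT_0\1_{[s,t]}E\, ,\label{id1}\\
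\bT_0=\bV+\la\bV\cu\bV\, ,\qquad\text{where }\ (\cu f)_t:=PS_t\int_{s_*}^tU(t,s)\big[-\imath S_{-s}Pf_s\big]ds\, .\label{id2}
\end{gather}
Note that $\cu f=\nabla_hz$ for $h_s=-\imath S_{-s}Pf_s$. By \eqref{id1} and Lemma \ref{lem:lin},
\begin{equation}\label{LT}
\cl\lesssim N^\eps(1+\|\bT_0\|)\, .
\end{equation}

\subsection{Short times: extrapolation in the coupling constant}

\begin{proposition}\label{prop:short}
Fix $\gamma>0$. If $|J|\leq N^{-\gamma}$, then $\|\bT_0\|\prec1$ and $\cl\prec1$.
\end{proposition}

\begin{proof}
Denote by $v^g,\bV^g,\cu^g,\bT_0^g$ the objects attached to the coupling $g$, for the same $W$. Apply \eqref{dyson} to the $L^2$-valued integrand $B_r(W_r)$, which has size $N^C$:
\begin{equation}\label{vg}
v^g_t=p_t(g)+g^{K+2}\int_{s_*}^t\cR_K(r,t)(W+v^g_r)\,dr\, ,\qquad p_t(g):=\sum_{k\leq K}g^{k+1}\co_k(s_*,t)(W)\, .
\end{equation}
By Lemmas \ref{lem:poly} and \ref{lem:young}, for each deterministic bounded $g$,
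\begin{gather*}
\sup_t\big(\|p_t(g)\|+\|\nabla p_t(g)\|\big)\prec N^C\, ,\\
\sup_t\int_{s_*}^t\big(\|\cR_K(r,t)\|+\|\rD\cR_K(r,t)\|\big)(W+v_r^g)\,dr\prec N^{C-\gamma K/2}\, .
\end{gather*}
Apply $\nabla$ to \eqref{vg}. The remainder contributes a term $\prec N^{C-\gamma K/2}(1+\sup_r\|\nabla v_r^g\|)$, which can be absorbed when $K$ is large. Thus $v^g-p(g)$ and $\nabla v^g-\nabla p(g)$ are $\prec N^{C-\gamma K/2}$, uniformly in time.

Now $\bV^g$ is a quadratic function of $v^g$, and $\cu^g$ is an affine function of $\nabla v^g$. Substitute $p(g)$ and $\nabla p(g)$ for $v^g$ and $\nabla v^g$ in \eqref{id2}. This produces a random operator-valued polynomial $\mathbb Q(g)$, of degree at most $d=5K+6$. We fix $K=K(\gamma)$ so large that
$$\|\bT^g_0-\mathbb Q(g)\|_{\cx\to\cx'}\lesssim\|\bT^g_0-\mathbb Q(g)\|_{L^2\to L^2}\prec1\, .$$

Let $\eps>0$ and $g_i:=iN^{-\eps}$ for $0\leq i\leq d$. Lemmas \ref{lem:model} and \ref{lem:prod} give $\|\bV^{g_i}\|\prec1$. Outside an event of probability $O(N^{-A})$, the series defining $\bT_0^{g_i}$ then converges geometrically from $\cx$ to $\cx'$. Hence $\|\mathbb Q(g_i)\|\prec1$ for each $i$. Lagrange interpolation yields $\|\mathbb Q(\la)\|\prec N^{d\eps}$. Since $d$ does not depend on $\eps$, we get $\|\bT_0\|\prec1$. The bound on $\cl$ follows from \eqref{LT}.
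\end{proof}

\begin{corollary}\label{cor:damp}
Fix $\gamma>0$ and let $\La=N^{2\gamma}$. For any $J$,
$$\sup_{s\leq t}e^{-\La(t-s)/2}\|U(t,s)\|\prec N^2\, ,\qquad\|\bT_\La\|\prec\La^2\, .$$
\end{corollary}

\begin{proof}
By Lemma \ref{lem:inv} and causality, Proposition \ref{prop:short} applies to $\1_I\bT_0\1_I$ and to the propagator on $I$, for any $I\subset J$ with $|I|\leq N^{-\gamma}$. So $\|U(t,s)\|\leq N^{2+(t-s)N^\gamma}$ for all $s\leq t$, outside an event of probability $O(N^{-A})$. This gives the first bound.

Next, cut $J$ into $O(\La)$ intervals $I_i$ of length at most $\La^{-1}$. The block $\1_{I_j}\bT_\La\1_{I_i}$ vanishes for $j<i$. If $I_i\cup I_j$ lies in an interval of length $N^{-\gamma}$, the block is $\prec1$, by Lemma \ref{lem:lin}$(i)$ applied to the exponential factors. Otherwise \eqref{id2} shows that its norm on $L^2$ is $\prec N^Ce^{-N^\gamma/4}$.
\end{proof}

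\subsection{Long times: reduction to a weak norm}

\begin{proposition}\label{prop:long}
For any $J$, we have $\cl+\|\bT_0\|\prec\Theta$ and $\Theta\prec\cl$.
\end{proposition}

\begin{proof}
Let $\La=N^{2\gamma}$. Since $\gamma>0$ is arbitrary, we may lose fixed powers of $\La$. We start from the resolvent identities
\begin{equation}\label{res}
\bT_0=\bT_\La+\la\bT_0R_\La\bT_\La=\bT_\La+\la\bT_\La R_\La\bT_0\, .
\end{equation}
If $f$ is supported in $J\times\ck$, then on this set
$$R_\La f=PS_t\int_{s_*}^th\, ,\qquad\text{with }\ h_r:=-\imath\La\int_{s_*}^re^{-\La(r-s)}S_{-s}Pf_s\,ds\, .$$
Lemma \ref{lem:lin} gives $\|h\|_{L^2}\lesssim N^\eps\La\|f\|_{\cx'}$. By \eqref{id1}, $\|\bT_0R_\La f\|_\cy\lesssim N^\eps\La\Theta\|f\|_{\cx'}$. The first identity in \eqref{res} therefore yields $\|\bT_0\|_{\cx\to\cy}\prec\La^3\Theta$. Inserting this in the second one, and using Lemma \ref{lem:lin}$(iii)$, we get $\|\bT_0\|\prec\La^6\Theta$. Together with \eqref{LT}, this is the first claim.

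Conversely, $\|F\|_\cy\prec1$ by \eqref{transfer}. The function $w:=\nabla_h(W+v)=\int_{s_*}^\cdot U(\cdot,s)h_s\,ds$ solves $(\partial_t+\La)w=\la\,\rd B[w]+h+\La w$. Hence
$$\nabla_hF=\bT_\La\Big(PS_t\int_{s_*}^te^{-\La(t-s)}(h_s+\La w_s)\,ds\Big)\, .$$
By Lemma \ref{lem:lin} and Corollary \ref{cor:damp}, $\|\nabla F\|_{\cx'}\prec\La^3\cl$.
\end{proof}

\subsection{Varying the truncation}

\begin{proposition}\label{prop:dot}
There is $\kappa>0$ such that, at each point of a segment at scale $N$,
$$\|\dot F\|_\cy+\|\nabla\dot F\|_\cy\prec N^{-\kappa}\Theta^4\, .$$
\end{proposition}

\begin{proof}
With the exponents of Proposition \ref{prop:picard}, set $\kappa:=\min(\frac18,\frac{c_0}3,\dots,\frac{c_5}3)$ and $\La:=N^\kappa$. Write $\dot B_r$ for $(\partial_aB_r)(W_r+v_r)$, and define
$$w^\La_t:=\la\int_{s_*}^te^{-\La(t-r)}U(t,r)\dot B_r\,dr\, ,\qquad\dot F^\La:=\bV\big(\dot PS_t(W_t+v_t)+PS_tw^\La_t\big)\, .$$
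For $\La=0$ these formulas give $\dot v$ and $\dot F$. We have $(\partial_t+\La)w^\La=-\imath\la S_{-t}(P\dot F^\La+\dot PF)$, so that $PS_tw^\La=\la G_\La\dot F^\La+\la G'_\La F$ on $J\times\ck$. Subtract this from the same identity for $\La=0$, and solve for $\dot F-\dot F^\La$. The result is
\begin{equation}\label{dotF}
\dot F=\dot F^\La+\la\bT_0\big(R_\La\dot F^\La+R'_\La F\big)\, .
\end{equation}

\noindent\textbf{Step 1: the damped term.} We claim that
\begin{equation}\label{claim}
\|\dot F^\La\|_\cy+\|\nabla\dot F^\La\|_\cy\prec\La^{-2}\cl\, .
\end{equation}
For $I=[s,t]\subset J$, let $\dot F^I$ be the $a$-derivative of $\1_I\cn(z)$ when $v_s$ is kept frozen. The corresponding derivative of $v_r$ is $w^s_r:=\la\int_s^rU(r,r')\dot B_{r'}dr'$. For $r\leq r'$ we have $\iint_{s<r,\,t>r'}\La^2e^{-\La(t-s)}ds\,dt=e^{-\La(r'-r)}$. Consequently $\dot F^\La=\int\dot F^I\,\pi(dI)$, where $\pi$ is the image of the measure $\La^2e^{-\La(t-s)}ds\,dt$, on intervals $[s,t]\subset\R$ meeting $J$, under $[s,t]\mapsto[s,t]\cap J$. This measure satisfies
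\begin{equation}\label{pi}
\int e^{\La|I|/2}|I|^{k/2}\,\pi(dI)\lesssim\La^{1-k/2}\, .
\end{equation}
Differentiating \eqref{dyson} for the integrand \eqref{mainf} gives
$$\dot F^I=\sum_{k\leq K}\la^k\dot\co_k(I)(W+v_s)+\la^{K+1}\int_s^t\big(\dot\cR_K(r,t)+\partial\cR_K(r,t)[w^s_r]\big)(W+v_r)\,dr\, .$$
Under $\nabla_h$, the path $W+v_r$ moves in the direction $(\nabla_hv_r,h)$, which has norm $O(\cl)$. Corollary \ref{cor:damp} and Duhamel's formula give
$$\sup_{s\leq r}e^{-\La(r-s)/2}\big(\|w^s_r\|+\cl^{-1}\|\nabla w^s_r\|\big)\prec N^C\, .$$
We factor out these suprema and $\cl$. What remains are integrals of norms of polynomials and of their first two derivatives, to which we apply Minkowski's inequality and Lemma \ref{lem:poly}. The left-hand side of \eqref{claim} is then
$$\prec\cl\,\Big(\sum_{k\leq K}\int\|\dot\co_k(I)\|_\star\,\pi(dI)+N^C\La^{1-K/2}\Big)\, .$$
For $k\leq5$ the integral is $\lesssim\La N^{-c_k}\leq\La^{-2}$. For $k\geq6$ it is $\lesssim N^\eps\La^{-2}$, by \eqref{iter} and \eqref{pi}. Taking $K$ large proves \eqref{claim}.

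\smallskip
\noindent\textbf{Step 2: conclusion.} On $J\times\ck$ we have $\nabla_hz=(1+\la G_0\bT_0)(\chi_0PS_t\int_{s_*}^th)$. The right-hand side is $\prec\Theta$ in $\cx$, and $\|\nabla_hz\|_{L^\infty}\lesssim N^{1/2}\cl$. Lemma \ref{lem:prod} thus gives $\|\nabla\bV\|\prec\Theta$. Since
$$\nabla\bT_0=(1+\la\bT_0G_0)(\nabla\bV)(1+\la G_0\bT_0)\, ,$$
we obtain $\|\nabla\bT_0\|\prec\Theta^3$. By \eqref{claim} and Lemma \ref{lem:lin}$(iii)$, the function $R_\La\dot F^\La+R'_\La F$ and its gradient are $\prec(\La^{-1}+\La N^{-1/4})\Theta\lesssim\La^{-1}\Theta$ in $\cx$. Insert these bounds in \eqref{dotF} and in its gradient.
\end{proof}

\begin{corollary}\label{cor:step}
Consider a segment at scale $N$. Outside an event of probability $O(N^{-A})$,
$$\Theta(0)\leq N^{\kappa/16}\quad\Longrightarrow\quad\|F(1)-F(0)\|_\cy+|\Theta(1)-\Theta(0)|\leq N^{-\kappa/8}\, ,$$
where the argument is the parameter $a$.
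\end{corollary}

\begin{proof}
The exceptional events depend on $a$, so some care is needed. Set $\Xi(a):=N+\cl+\sup_t\|v_t\|_{L^2}$ and $e(a):=\|\dot F\|_\cy+\|\nabla\dot F\|_\cy$, so that $|\dot\Theta|\leq e$. Call $a$ \emph{good} if the solution exists on $J$, $e\leq N^{-\kappa/2}\Theta^4$, and $\Xi\leq N^C\Theta$. By \eqref{crude} and Propositions \ref{prop:long} and \ref{prop:dot}, a given $a$ is good with probability $1-O(N^{-A})$. Fix a large $A_1$. By Fubini's theorem and Markov's inequality, we may assume that $0$ is good and that the other parameters which are not good have measure at most $N^{-A_1}$. We may also assume that $|P\Psi|+|\dot P\Psi|\leq N$ on $J\times\ck$ for all $a$.

The set of $a$ for which the solution exists on $J$ is open. On this set, the variational equations give the deterministic bound $|\dot\Xi|+e\lesssim\Xi^{C}$. Hence there is $C_1$ such that, within distance $N^{-C_1}$ of a good point where $\Theta\leq N$, the solution exists and $e\leq N^{C_1}$. We choose $A_1:=C_1+1$.

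Let $a^*$ be the supremum of those $a$ such that, on $[0,a]$, the solution exists and $\Theta\leq\Theta(0)+1$. Each point of $[0,a^*]$ is within $2N^{-A_1}$ of a good point of $[0,a^*)$. So the solution exists near $a^*$, and for large $N$
$$\int_0^{a^*}e(a)\,da\leq N^{-\kappa/2}(\Theta(0)+1)^4+N^{-1}\leq\tfrac12N^{-\kappa/8}\, .$$
This forces $a^*=1$ and gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:end}

Let $v_n,F_n,\Theta_n,\cl_n$ correspond to the truncation $P_n$ with profile $m^0$. Since $P_n$ and $P_{n+1}$ are joined by a segment, Corollary \ref{cor:step} can be iterated. For large $n_0$ and any $J$, outside an event of probability $O(2^{-An_0})$,
\begin{equation}\label{iterate}
\Theta_{n_0}\leq2^{\kappa n_0/32}\quad\Longrightarrow\quad\Theta_n\leq\Theta_{n_0}+1\ \text{ and }\ \|F_{n+1}-F_n\|_\cy\leq2^{-\kappa n/8}\quad\text{for all }n\geq n_0\, .
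\end{equation}

\noindent\textbf{Step 1: the hypothesis of \eqref{iterate} on $[0,T]$.} Suppose first that $|J|\leq2^{-n_0}$. Then $\Theta_{n_0}\prec1$, by Propositions \ref{prop:short} and \ref{prop:long}. So $\sup_n\Theta_n<\infty$ outside an event of probability $O(4^{-n_0})$. By Proposition \ref{prop:long} again,
$$\limsup_{n\to\infty}\bP(\cl_n>2^{\eps n})\leq C4^{-n_0}\qquad\text{for every }\eps>0\, ,$$
with $C$ independent of $\eps$. Now cut $[0,T]$ into $O(2^{n_0})$ such intervals. For fixed $n$, Lemma \ref{lem:inv} shows that the propagator of the solution on $[0,T]$, restricted to one of them, has the law just considered. Propagators multiply, and $\eps$ may be chosen after $n_0$. Hence, for $J=[0,T]$, we have $\limsup_n\bP(\cl_n>2^{\eps n})\leq C2^{-n_0}$ for all $\eps$ and $n_0$. This upper limit is therefore $0$. Since $\Theta_n\prec\cl_n$, it follows that $\bP(\Theta_n>2^{\kappa n/32})\to0$.

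From now on $J=[0,T]$. By \eqref{iterate}, almost surely $(\Theta_n)$ is bounded and $F_n$ converges in $\cy$ to some $F$, with error $O(2^{-\kappa n/8})$. Apply Corollary \ref{cor:step} to the segments joining $m^0(2^{-n}\cdot)$ to $m^1(2^{-n}\cdot)$. It shows that the profile $m^1$ gives the same limit, at the same rate. The profiles $m^0$ and $m^1$ were arbitrary.

\smallskip
\noindent\textbf{Step 2: proof of $(i)$ and $(iii)$.} For $2^{-n}\leq\delta\leq T$, estimate \eqref{transfer} gives $\sup_{|I|\leq\delta}\|\1_IF_n\|_\cy\prec\delta^{1/2}$. Mollify $\1_{(-\infty,t]}$ at scale $\delta$. The result is a multiplier of norm $O(\delta^{-C})$ on elements of $\cy$ supported in $[0,T]\times\R$, and the error is an average of functions $\pm\1_I$ with $|I|\leq\delta$. Taking for $\delta$ a small negative power of $2^n$, we obtain almost surely
$$\sup_t\|\1_{[0,t]}(F_{n+1}-F_n)\|_\cy=O(2^{-cn})\, .$$
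Now $\hat v_n(t,\eta)=-\imath\la\,m^0(2^{-n}\eta)\,\widehat{\1_{[0,t]}F_n}(\eta^2,\eta)$. Moreover $|\hat f(\eta^2,\eta)|\lesssim\jb\eta^C\|f\|_\cy$ for $f$ supported in $[0,T]\times\ck$. Consequently there is $v$ such that
\begin{equation}\label{weakconv}
\sup_{t\leq T}\|v_n(t)-v(t)\|_{H^{-C}}=O(2^{-cn})\, .
\end{equation}
Set $u_t:=S_t(W_t+v_t)$. This process is adapted, and it does not depend on the profile because $F$ does not.

At each time, $S_tv_n(t)$ is the difference of two white noises. Hence $\sup_t\|\chi S_tv_n(t)\|_{\cw^{-\alpha',\infty}}\prec1$ for $\frac12<\alpha'<\alpha$. Interpolating this bound with \eqref{weakconv}, for the differences $v_{n+1}-v_n$, proves $(i)$. Assertion $(iii)$ follows from Proposition \ref{prop:trunc}.

\smallskip
\noindent\textbf{Step 3: proof of $(ii)$.} Passing to the limit in \eqref{trunc} gives $\imath\partial_tu-\Delta u=\la F+\sqrt\nu\xi$. We must show that $\1_J\cn(P_nu)\to F$. Let $n':=A_0n$. If the integer $A_0$ is large, \eqref{weakconv} implies that $\cn(P_nu)-\cn(P_nu_{n'})\to0$ uniformly.

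The difference $F_{n'}-\1_J\cn(P_nu_{n'})$ is a sum over the segments at scales $N=2^j$, $n\leq j<n'$. Each term is the integral over $a\in[0,1]$ of $\int_0^T\dot f_r(W+v_{n'}(r))\,dr$, with $f$ as in \eqref{mainf}. Cut $[0,T]$ into intervals of length $\delta=N^{-\gamma}$, and apply \eqref{dyson} on each of them with $K$ large. By Proposition \ref{prop:picard}$(b)$ and \eqref{iter}, the norm of this term in $L^2(\Omega;\cy)$ is
$$\lesssim\delta^{-1}\big(N^{-c_0}+N^{-c_1}+N^{-c_2}+N^\eps\delta^{3/2}\big)\, .$$
For small $\gamma$ this is a negative power of $N$. The Borel--Cantelli lemma yields $(ii)$.

Finally, if $\sigma>0$ and $\phi\in L^2$, the laws of $\phi+\sqrt\sigma\zeta$ and $\sqrt\sigma\zeta$ are equivalent by the Cameron--Martin theorem. The almost sure statements $(i)$ and $(ii)$ therefore carry over. \qed

\section{Appendix: proof of Proposition \ref{prop:picard}}\label{sec:app}

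We treat $(a)$ and $(b)$ together. Let $m$ be the symbol used in the integrand and $m'$ the one used in the generator. In case $(a)$, $m'=m$. In case $(b)$, $m'$ does not depend on $a$. In both cases the quantity to be estimated is $\dot\co_k$.

Let $\co^\eta_k$ be the iterates of the scalar integrand $f^\eta_r:=\int\cn(Z_r)e^{-\imath(\eta x+\eta^2r)}dx$. We will prove by induction on $k$ that, for some $c=c(k)>0$,
\begin{equation}\label{goal}
\|\dot\co^\eta_k(I)\|_\star\lesssim\jb\eta N^{-c}\, .
\end{equation}
This implies the proposition. Indeed, the Fourier transform of $\co_k$ at $(\tau,\eta)$ is the iterate of $e^{-\imath r(\tau-\eta^2)}f^\eta_r$. Its derivative is $O(N^\eps)$ by \eqref{iter}. It is also $O(\sw^2N^{-c})$, as one sees by writing the exponential as a superposition of functions $\1_{r\leq t'}$. Interpolating and integrating against $\sw^{-5/2}$ gives the claim.

Let $\gamma>0$ be small, $\delta:=N^{-\gamma}$ and $M:=N^{2\gamma}$. By \eqref{iter},
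\begin{equation}\label{cell}
\|\dot\co_k^\eta(I)\|_\star\lesssim N^\eps\quad\text{for all }I\, ,\qquad\|\dot\co_k^\eta(I)\|_\star\lesssim N^\eps\delta^{(k+1)/2}\quad\text{if }|I|\leq\delta\, .
\end{equation}
We may therefore assume that $|\eta|\leq M$ and $|I|\geq\delta$. \emph{Negligible} means $O(N^{-A})$.

\subsection{The cubic term}

The linear part in \eqref{wick} is $\Psi_r$ tested against a multiple of $P\theta P^2(\theta e^{\imath\eta x})$. The $a$-derivative of this function is negligible in $L^2$.

For the Wick part, let $k_1,k_3$ be the frequencies of the two factors $Z$, and $k_2$ that of $\bar Z$. We use the coordinates
$$k_1=p+y'\, ,\quad k_3=p+y\, ,\quad k_2=p+y+y'\, ,\qquad\text{in which}\qquad k_1^2-k_2^2+k_3^2=p^2-2yy'\, .$$
Let $\vartheta(k):=\int\theta e^{\imath kx}dx$. Up to a constant, the symmetrized kernel of $f_r^\eta$ is $m(k_1)m(k_2)m(k_3)\,\Gamma_\eta\,e^{\imath r(p^2-\eta^2-2yy')}$, where
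\begin{equation}\label{Gamma}
\Gamma_\eta:=\vartheta(p-\eta)-\vartheta(p-\eta+y)\vartheta(-y)-\vartheta(p-\eta+y')\vartheta(-y')\, .
\end{equation}
This function decays rapidly in $p-\eta$, so we may restrict to $|p|\lesssim M$. After differentiation in $a$ we have $\max(|y|,|y'|)\sim N$, say $|y'|\sim N$. The last term of \eqref{Gamma} is then negligible. Since $\vartheta(0)=1$,
\begin{equation}\label{vanish}
|\vartheta(p-\eta)-\vartheta(p-\eta+y)\vartheta(-y)|\lesssim\min(1,|y|)\, .
\end{equation}
This is the effect of the counterterm. The time integral is $O(M^2/|yy'|)$, and therefore
$$\|\dot\co^\eta_0(I)\|_\star^2\lesssim M^5\iint_{|y'|\sim N}\frac{\min(1,y^2)}{(yy')^2}\,dy\,dy'\lesssim M^5N^{-1}\, .$$
This proves \eqref{goal} for $k=0$.

\subsection{Reduction to the quintic term}

Let $k\geq1$, and assume \eqref{goal} for all smaller indices. Set $\mathbf A^j_I:=\int_{r_1<\dots<r_j\text{ in }I}\ca_{r_1}\cdots\ca_{r_j}$. The proof of Lemma \ref{lem:young} shows that $\mathbf A_I^j$ and $\dot{\mathbf A}_I^j$ have norm $O(N^\eps)$. Cut $I$ into equal cells $I_i$, of length between $\delta/2$ and $\delta$. Then $\co^\eta_k(I)-\sum_i\co^\eta_k(I_i)$ is a sum of $O(\delta^{-k-1})$ products
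\begin{equation}\label{products}
\mathbf A^{j_1}_{I_{i_1}}\cdots\mathbf A^{j_l}_{I_{i_l}}\co^\eta_{k'}(I_i)\, ,\qquad i_1<\dots<i_l<i\, ,\quad j_1,\dots,j_l\leq k\, ,\quad k'<k\, .
\end{equation}
We claim that their derivatives are $O(\jb\eta N^{-c})$, with $c$ independent of $\gamma$. In case $(b)$ the dot only acts on $\co^\eta_{k'}$, and this is the induction hypothesis.

In case $(a)$, consider a linear functional $\ell=\int W_t\bar\vp$ with $t\geq\sup I$, and set $|\ell|:=\|\vp\|_{L^2}+\|\jb\cdot\hat\vp\|_{L^1}$. We have
$$\mathbf A^j_I\ell=\frac{-\imath}{2\pi}\int m(\eta)\overline{\hat\vp(\eta)}\,\co^\eta_{j-1}(I)\,d\eta\, ,$$
so $\|\dot{\mathbf A}^j_I\ell\|_\star\lesssim N^{-c}|\ell|$ for $j\leq k$. Say that a polynomial has \emph{mass} at most $\mu$ if it is an integral of products $\prod\ell_i$ of such functionals and their conjugates, the corresponding integral of $\prod|\ell_i|$ being at most $\mu$. The $\ca_r$ are derivations, so $\mathbf A_I^j(\co\co')=\sum_i\mathbf A_I^i\co\cdot\mathbf A_I^{j-i}\co'$. By hypercontractivity, $\|\dot{\mathbf A}^j_I\co\|_\star\lesssim N^{-c}\mu$ for $j\leq k$ and $\co$ of mass $\mu$, with a smaller $c$.

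Call a family of polynomials $\co$, indexed by the truncations, \emph{tame} if its mass is $O(N^{C'})$ and if $\|\dot\co\|_\star\lesssim N^{-c'}$ along every segment, for some $C',c'>0$. The family $\jb\eta^{-1}\co^\eta_{k'}(I_i)$ is tame. It remains to check that $\mathbf A^j_I$, $j\leq k$, preserves tameness. The bound on the mass is clear, and $\|\mathbf A_I^j\dot\co\|_\star\lesssim N^{\eps-c'}$. Let $\co^{(L)}$ be the member of the family with symbol $m^0(\cdot/L)$, where $L\leq N$ is dyadic. Summing over segments gives $\|\co-\co^{(L)}\|_\star\lesssim L^{-c'}$. Hence
$$\|\dot{\mathbf A}_I^j\co\|_\star\lesssim N^{-c}L^{C'}+N^\eps L^{-c'}\, ,$$
which is a negative power of $N$ when $L$ is a small power of $N$. This proves the claim.

For small $\gamma$, the products \eqref{products} thus satisfy \eqref{goal} after summation. If $k\geq2$, the diagonal terms contribute $O(N^\eps\delta^{1/2})$ by \eqref{cell}, and the induction step is complete. It remains to bound $\sum_i\dot\co_1^\eta(I_i)$.

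\subsection{The quintic term}

The linear parts of $f^\eta$ and of $\ca$ contribute $O(N^\eps\delta^{3/2})$ to each cell, and we discard them. Let $X_i$ be what remains of $\dot\co^\eta_1(I_i)$, so that $\|X_i\|_\star\lesssim N^\eps\delta$. Let $\mathsf E$ be the operator which multiplies a chaos kernel by $\prod_lm^0(k_l/M)$, the product being over all its frequencies.

\smallskip
\noindent\textbf{Step 1: high frequencies decorrelate.} The variable $(1-\mathsf E)X_i$ is an integral, of total weight polynomial in $N$, of Wick products of factors $\psi(-\imath\partial_x)\Psi_r(x)$ and their conjugates, with $r\in I_i$ and $x\in\ck$. In each product, one of the symbols $\psi$ is supported in $|k|\gtrsim M$. Let $|i-j|\geq2$. The covariance of this factor with a factor from the cell $I_j$ is an oscillatory integral with phase $k(x-x')+k^2(r-r')$. The derivative of the phase is $\gtrsim M\delta=N^\gamma$ in absolute value, so the covariance is negligible. By Wick's formula, $(1-\mathsf E)X_i$ and $(1-\mathsf E)X_j$ are orthogonal up to a negligible error. Therefore
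$$\Big\|\sum_i(1-\mathsf E)X_i\Big\|_\star\lesssim N^\eps\delta^{1/2}\, .$$

\noindent\textbf{Step 2: low frequencies.} We show that the kernels of $\mathsf EX_i$ are pointwise $O(M^CN^{-1/3})$. They are supported in frequencies $O(M)$, and there are $O(\delta^{-1})$ cells. For small $\gamma$ this will finish the proof.

By \eqref{normal}, $\ca_{r'}$ annihilates either one variable of $f^\eta_r$, or the two variables $k_1,k_3$, or all three. The pairs $(k_1,k_2)$ and $(k_3,k_2)$ do not occur, owing to the cancellation noted after \eqref{normal}. Each annihilated variable gives a factor $\varsigma_{r'}q(k_l)e^{\pm\imath(r-r')k_l^2}$, where $q:=mm'$ is even. On the other variables $m=m'=1$, so the dot only acts on the factors $q$.

Freeze the dates and the remaining frequencies, and integrate in $r'$ with $t=r-r'$ fixed. The time integral becomes
$$\mathcal I(\Phi)=\int_0^\infty e^{\imath t\Phi}\beta(t)\,dt\, ,\qquad\Phi=\sum_{l\text{ annihilated}}\pm k_l^2\, .$$
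Here $\beta$ does not depend on the annihilated frequencies. It is bounded, continuous and compactly supported, and $\beta'$ has total variation $O(M^4)$. Thus
\begin{equation}\label{Ibeta}
|\mathcal I(\Phi)|\lesssim1\, ,\qquad\mathcal I(\Phi)=\imath\beta(0)\Phi^{-1}+O(M^4\Phi^{-2})\, .
\end{equation}

If one variable is annihilated, it has size $N$. Then $|p|\sim N$ and $\Gamma_\eta$ is negligible. If $k_1$ and $k_3$ are annihilated, then $\Phi\gtrsim N^2$ and $\Gamma_\eta$ is integrable in $k_1+k_3$. The kernel is $O(M^4N^{-1})$.

Suppose that all three variables are annihilated, and let $\eta'$ be the frequency of the created one. Up to a constant and a negligible error, the kernel is
$$\int_{|p|\lesssim M}dp\iint\Gamma_\eta\overline{\Gamma_{\eta'}}\;\varrho\;\mathcal I(p^2-2yy')\,dy\,dy'\, ,\qquad\varrho:=\partial_a\big[q(p+y)q(p+y')q(p+y+y')\big]\, .$$
On the support of $\varrho$ we have $\max(|y|,|y'|)\sim N$. We drop the negligible terms of $\Gamma_\eta$ and $\Gamma_{\eta'}$, so that \eqref{vanish} is available. By \eqref{Ibeta},
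$$\mathcal I(p^2-2yy')=-\frac{\imath\beta(0)}{2yy'}+O\big(M^4(yy')^{-2}\big)\, .$$
As for the cubic term, the error contributes $O(M^CN^{-1})$. We are left with the integral of $\Gamma_\eta\overline{\Gamma_{\eta'}}\varrho/(yy')$ for fixed $p$, which we split into two regions.

\emph{The region $\min(|y|,|y'|)\leq N^{1/2}$.} Say $|y|\leq N^{1/2}$. Then $\Gamma_\eta\overline{\Gamma_{\eta'}}$ does not depend on $y'$ and is $O(\min(1,y^2))$. Moreover $\varrho=\partial_a[q(y')^2]+O(N^{-1/2})$. The main term is odd in $y'$ and integrates to zero. The error is $O(N^{-1/2}\log N)$.

\emph{The region $|y|,|y'|>N^{1/2}$.} Up to a negligible error, $\Gamma_\eta\overline{\Gamma_{\eta'}}$ does not depend on $(y,y')$. Setting $p=0$ in $\varrho$ costs $O(MN^{-1}\log^2N)$. Put $y'':=-y-y'$. Since $q$ is even, $\varrho$ is now a symmetric function of $(y,y',y'')$. The part $|y''|\leq N^{1/2}$, on which $|y|\sim|y'|\sim N$, contributes $O(N^{-1/2})$. The rest of the region is invariant under permutations of $(y,y',y'')$. Its contribution vanishes, because
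$$\frac1{yy'}+\frac1{y'y''}+\frac1{y''y}=\frac{y+y'+y''}{yy'y''}=0\, .$$
This proves \eqref{goal} for $k=1$, and with it Proposition \ref{prop:picard}. \qed

\end{document}
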